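\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\Li}{\mathrm{Li}}

\begin{document}
\title{A rigorous bound on the critical temperature of a trapped Bose gas beyond mean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an upper bound on the critical temperature of a harmonically trapped Bose gas with repulsive short-range interactions, hard spheres included, in the thermodynamic limit. The bound contains the negative mean-field shift and the leading, logarithmic, correction due to critical fluctuations, each with the coefficient predicted by field theory. It follows from a proof that no condensate forms up to a positive chemical potential, which lies below the Hartree-Fock threshold by the two-loop logarithm. A matching lower bound is not proved.
\end{abstract}
\maketitle

Few phase transitions allow as close a contact between microscopic theory and experiment as the condensation of a dilute atomic gas. The interaction is characterized by the scattering length $a$, which is small compared with the thermal wavelength $\lambda=(2\pi\hbar^2/Mk_{\rm B}T)^{1/2}$. Perturbation theory nevertheless fails at the transition. It is therefore natural to ask how much of the accepted theory of the critical temperature $T_{\rm c}$ can be proved from the many-body Hamiltonian.

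Gerbier {\it et al.} \cite{gerbier} found that $T_{\rm c}$ of a trapped $^{87}$Rb gas lies below the ideal-gas value, as mean-field theory predicts \cite{gps}. Critical fluctuations were below their resolution, and were detected later \cite{smith}. Rigorous results lag behind. In a trap, the shift is not resolved in the Gross-Pitaevskii limit \cite{dsy}, and has been derived for weak interactions whose range is the size of the cloud \cite{ds}. For a fixed short-range potential, Seiringer and Ueltschi \cite{su} bounded $T_{\rm c}$ of the uniform gas, and Nam {\it et al.} \cite{nnss} recently improved their constant. Both proofs need a negative chemical potential $\mu$, whereas the transition is expected at $\mu>0$. A logarithmic renormalization of $\mu$ has been established for soft potentials in a finite-volume scaling limit \cite{nzz}. In this Letter, we exclude condensation at positive $\mu$, uniformly in the volume, with enough precision to capture the effect of critical fluctuations on $T_{\rm c}$.

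An ideal gas of $N$ atoms in a harmonic trap of mean frequency $\bar\omega$ condenses at $k_{\rm B}T_0=\hbar\bar\omega[N/\zeta(3)]^{1/3}$. Let $x=a/\lambda$, and let $x_0$ be its value at $T_0$. Using effective field theory and the local density approximation, Arnold and Tom\'a\v{s}ik \cite{at} predicted
\begin{equation}\label{AT}
T_{\rm c}/T_0=1-a_1x_0+a_2x_0^2\ln(1/x_0)+O(x_0^2),
\end{equation}
where, with $S=\sum_{i,j\ge1}(ij)^{-3/2}(i+j)^{-1/2}$,
\[
a_1=\frac{4\zeta(2)\zeta(3/2)-2S}{3\zeta(3)}\approx3.426,\qquad
a_2=\frac{32\pi\zeta(2)}{3\zeta(3)}\approx45.86 .
\]
The linear term is the shift of \cite{gps,gerbier}. The logarithm is the leading effect of critical fluctuations (see also \cite{hbbl}).

We consider a radial pair potential $v\ge0$ of finite range, bounded below by a positive constant near the origin. It may be infinite. We work in the grand-canonical ensemble, and write $L=\ln(1/x)$. Constants $c,C,K,x_*$ are positive and depend only on the ratio of the range to $a$. We prove two statements for $x\le x_*$.

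First, let the external potential be any confining $V\ge0$, and suppose that
\begin{equation}\label{z}
e^{\mu/k_{\rm B}T}\le z\equiv1+4\zeta(3/2)\,x-32\pi x^2L-Kx^2L^{2/3}.
\end{equation}
Then the one-body density matrix $\gamma$ obeys
\begin{equation}\label{A}
\|\gamma\|\le X,\qquad \lambda^3\gamma(r,r')\le CX^2e^{-|r-r'|/2X\lambda},\qquad X=Cx^{-2}L^{-2/3},
\end{equation}
where $\|\gamma\|$ is its largest eigenvalue. These bounds do not depend on the size of the system.

Second, let the trap be harmonic, and let all its frequencies tend to zero. The mean atom number at fugacity $z$ then satisfies
\begin{equation}\label{B}
\liminf\Big(\frac{\hbar\bar\omega}{k_{\rm B}T}\Big)^3\frac{N}{\zeta(3)}\ge1+3a_1x-3a_2x^2L-Cx^2L^{2/3}.
\end{equation}

Since $N$ increases with $\mu$, Eq.~(\ref{A}) applies to any smaller atom number. We solve for $T$, using $x=x_0(T/T_0)^{1/2}$, and obtain in the limit $N\to\infty$ at fixed $N\bar\omega^3$
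\begin{equation}\label{main}
\frac{T_{\rm c}}{T_0}\le1-a_1x_0+a_2x_0^2\ln\frac1{x_0}+Cx_0^2\Big(\ln\frac1{x_0}\Big)^{2/3}.
\end{equation}
The precise meaning is that $\|\gamma\|$ stays bounded at every higher temperature in the dilute range $x\le x_*$.

Our setup is the Feynman-Kac representation \cite{ginibre,su}. From now on lengths are in units of $\lambda$ and energies in units of $k_{\rm B}T$. We write $g=2x$ and $\zeta=\zeta(3/2)$, and $b\asymp x$ is the range of $v$. A {\it leg} $w$ is a Brownian path of unit duration from $w^-$ to $w^+$, with transition density $p_t(r)=t^{-3/2}e^{-\pi r^2/t}$. The measure $dw$ includes integration over both endpoints, and $\int_r$ fixes the starting point at $r$. Two legs collide with weight
\[
f(w,w')=1-\exp\Big[-\int_0^1v\big(w(t)-w'(t)\big)\,dt\Big].
\]

An {\it environment} is a weight $\phi(w)$ that vanishes unless $w$ stays in a fixed box $\Lambda$. We require it to be a product of two factors in $[0,1]$, one for each half of the leg. Let $Z(\phi)$ be the partition function of closed cycles of legs, with a factor $z\phi(w)$ for each leg and $1-f$ for each pair of legs. The physical gas corresponds to $\phi=z^{-1}e^{\mu-\int V(w)dt}$ inside $\Lambda$. Since $n$ particles in $\Lambda$ have interaction energy at least $c_\Lambda n^2-C_\Lambda n$, all series converge at any fugacity. Our bounds are uniform in $\Lambda$, which can be removed at the end.

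If a set $\alpha$ of legs is frozen, the others see the environment $\phi_\alpha(w)=\phi(w)\prod_{w'\in\alpha}[1-f(w,w')]$. An open path $\alpha=(w_1,\dots,w_k)$ has weight
\begin{equation}\label{Q}
Q_\phi(\alpha)=z^k\prod_i\phi(w_i)\prod_{i<j}[1-f(w_i,w_j)]\,\frac{Z(\phi_\alpha)}{Z(\phi)}\le z^k\prod_i\phi(w_i).
\end{equation}
Summing over paths from $r$ to $r'$ gives the density matrix $\gamma_\phi(r,r')$. We set $G_\phi=\delta+\gamma_\phi$, which includes the empty path. For any splitting of the legs into two sets,
\begin{equation}\label{chain}
Q_\phi(\alpha\cup\alpha')=Q_\phi(\alpha)\,Q_{\phi_\alpha}(\alpha').
\end{equation}

We shall expand in the collisions of the first leg, as in the lace expansion \cite{bs,bkm} and the skeleton inequalities \cite{bfs}. The latter rely on correlation inequalities, which are not available here. We replace them by bounds that hold in all environments at once. Recursions over modified activities were used for classical repulsive gases in \cite{mp}.

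Two facts about two-body collisions are needed. For the first, fix the four endpoints of $w$ and $w'$, so that the legs are independent bridges, with displacements $d$ and $d'$. Then
\begin{equation}\label{pin}
\big\|\mathbb E[f(w,w')\,|\,w]\big\|_2\le Cx\,e^{(d^2+d'^2)/10}\big[Y(w^--w'^-)+Y(w^+-w'^+)\big],\qquad Y(y)=\frac{e^{-cy^2}}{|y|}.
\end{equation}

To see this, write $w'$ as a straight line plus a standard bridge. Let $\varrho(t)$ be $w(t)$ minus that line, and $y=\varrho(0)$. On $[0,1/2]$, the law of the bridge is at most $2^{3/2}$ times that of free Brownian motion. Let $t_i=ib^2$, and let $o_i$ be the oscillation of $\varrho$ on $[t_{i-1},t_i]$. Suppose the free motion comes within $b$ of $\varrho$ in this interval. By the strong Markov property, it is then within $Cb+o_i$ of $\varrho(t_i)$ at time $t_i$ with probability at least $1/2$. For any $c\le\pi$, the collision probability in the interval is thus at most
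\[
C(b+o_i)^3\,t_i^{-3/2}\exp\big[-c\,(|\varrho(t_i)|-Cb-o_i)_+^2/t_i\big].
\]
Both $o_i/b$ and $|\varrho(t_i)-y|/\sqrt{t_i}$ are bounded by $|d-d'|$ plus a variable with uniformly Gaussian tails. For small $c$, this expression therefore has $L^2$ norm at most $Cb^3t_i^{-3/2}e^{-cy^2/2t_i}e^{(d^2+d'^2)/10}$. The sum over $i$ gives the first term of (\ref{pin}), and time reversal gives the second.

By the Cauchy-Schwarz inequality, (\ref{pin}) also bounds the mean of $f(w,w')f(w,w'')$. This yields a {\it counting rule}. Consider an integral over at most four legs, with $w^-$ fixed, that contains two different factors $f$. Let ends of legs be linked to starts of legs by $\delta$ functions or by bounded functions. If every leg is tied to $w$ through factors $f$ or $\delta$ links, the integral is $O(x^2)$. Indeed, apart from two locally square-integrable singularities $1/|y|$, the integrand has Gaussian decay in all remaining variables. Their arguments cannot vanish identically, because links never identify two starts or two ends.

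The second fact brings in the scattering length. Two colliding legs can be continued in two ways, which we label by $(r_1,r_2)=(w^+,w'^+)$ (direct) and $(r_1,r_2)=(w'^+,w^+)$ (exchange). If $B$ is $\delta$ plus a function bounded by $C$, then in both cases
\begin{equation}\label{contact}
\int_rdw\int dw'\,f(w,w')\,B(r_2-w'^-)\,\delta(r_1-r-d)=g\,(p_1*B)(0)\,p_1(d)+E(d).
\end{equation}
Here and below, $E$ denotes any function with $\|E\|_1+\|E\|_\infty\le Cx^2$.

For the proof, kill the relative motion, whose free kernel is $q_t=p_{2t}$, at rate $v$. Let $J_t(y,y')$ be the killed part of $q_t$, and $j_t=J_t1$ the killing probability. Beyond the range, $j_\infty=x/|y|$. Hence $j_\infty=\int_0^\infty q_s*\nu\,ds$, for a positive measure $\nu$ of mass $g$ supported in $|y|\le b$. The Markov property gives
\[
j_t=\int_0^tq_s*\nu\,ds+J_tj_\infty .
\]
Comparison with a hard sphere shows that $j_\infty\le\min(1,b/|y|)$, and that $j_t\le C\min(1,b/|y|)e^{-cy^2}$ for $t\le1$. The last term therefore has $L^1$ norm $\int j_tj_\infty\le Cx^2$. After the killing time $s$, the path continues freely from within $b$ of the origin. For $\psi$ bounded with two bounded derivatives, it follows that
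\[
\iint J_t(y,y')\psi(y'\mp y)=\int dy\int_0^td_sj_s(y)\,(q_{t-s}*\psi)(\mp y)+O(x^2)=gt\,(q_t*\psi)(0)+O(x^2),
\]
where the term $J_sj_\infty$ has been integrated by parts in $s$.

Now let $\rho_\mp$ be the density of $y'\mp y$ under $J_1=J_{1/2}q_{1/2}+q_{1/2}J_{1/2}-J_{1/2}^2$. In the first two terms, $q_{1/2}$ smooths the test function, and together they give $gq_1+E$. The third contributes at most $\int j_{1/2}^2$ to the $L^1$ norm, and at most the squared Hilbert-Schmidt norm of $J_{1/2}$ to the supremum. Both are $O(x^2)$, the latter by (\ref{pin}) at half duration. Thus $\rho_\mp=gp_2+E$. With the center of mass restored, $d$ and $d_2=r_2-w'^-$ have joint density $p_{1/2}(\frac{d+d_2}2)\rho_\mp(d-d_2)$. Since $p_{1/2}(\frac{d+d_2}2)p_2(d-d_2)=p_1(d)p_1(d_2)$, this proves (\ref{contact}).

We now come to the many-body problem. Let $u_\phi=G_\phi h$ with $h\ge0$, and let $p_\phi$ be the kernel of one leg weighted by $\phi$. Separate the first leg $w$ of a path from the rest $\alpha$:
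\[
Q_\phi(w\alpha)=z\phi(w)\,Q_\phi(\alpha)\,\frac{Z(\phi_{\alpha w})}{Z(\phi_\alpha)}\Big\{1-\sum_lf(w,w_l)\prod_{i<l}[1-f(w,w_i)]\Big\}.
\]
In the $l$th term, call $w'=w_l$ and rename $\alpha$ the legs that follow it. The legs that precede it form a path from $w^+$ to $w'^-$ in the environment $\phi_{\alpha ww'}$. In the term $1$, expand the ratio of partition functions by switching on the interaction with $w$ continuously, first on one half of the leg and then on the other. Differentiating $Z$ marks a leg $w'$ of a cycle, whose remainder runs from $w'^+$ to $w'^-$. We obtain the exact identity
\begin{align}
u_\phi(r)&=h(r)+z\,p_\phi u_\phi(r)-z^2\sum_{\rm dir,\,ex}\int_rdw\int dw'f(w,w')\int_{r_1}d\alpha\,Q_\phi(\alpha)\,h(\alpha^+)\,I,\label{id}\\
I&=\phi(w)\,\phi_\alpha(w')\Big\langle\frac{Z(\chi)}{Z(\phi_\alpha)}\,G_\chi(r_2,w'^-)\Big\rangle .\nonumber
\end{align}
Here $\alpha^+$ is the end of $\alpha$, and the empty path is included. In the exchange term, $\chi=\phi_{\alpha ww'}$. In the direct term, the brackets average over environments $\chi$ between $\phi_{\alpha ww'}$ and $\phi_{\alpha w'}$.

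The proof proceeds by continuity in a constant $\bar\phi\le1$. Let $\Gamma_0=\sum_{k\ge1}p_k$. This function is radially decreasing, comparable to $(1+|r|)^{-1}$, and at most $|r|^{-1}+C|r|^{-3}$. Assume that, in all environments $\phi\le\bar\phi$,
\begin{equation}\label{hyp}
G_\phi\le\Gamma\equiv\delta+\Gamma_0+\eta,\qquad \eta=xL^{4/3}.
\end{equation}
We show that the same bound then holds with $\eta/2$. The constants $C$ below do not depend on $K$, provided $x_*$ is chosen after $K$.

We begin with a lower bound. Put $I\le\Gamma(r_2-w'^-)$ in the kernel form of (\ref{id}), and use (\ref{contact}) with $(p_1*\Gamma)(0)=\zeta+\eta$. This gives
\[
G_\phi\ge\delta+\theta\,p_\phi G_\phi-\big[Cx\,p_{1-\phi}+|E|\big]\Gamma,\qquad \theta=z-2g(\zeta+\eta)\equiv1-\kappa^2,
\]
where $\kappa\asymp xL^{2/3}$. Define the free propagators $D_\phi=\sum_{k\ge0}(\theta p_\phi)^k$ and $D=\sum_{k\ge0}\theta^kp_k=\delta+\tilde D$. One has $\tilde D\le\Gamma_0$ and $\tilde D\le Ce^{-\kappa|r|}/(1+|r|)$. The kernel $D_\phi\theta p_{1-\phi}$ is bounded and has mass at most one. Moreover $D*|E|*\Gamma\le Cx^2(1/\kappa+\eta/\kappa^2)\le Cx$. Iteration therefore yields
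\begin{equation}\label{low}
G_\phi\ge D_\phi-Cx .
\end{equation}

We insert (\ref{low}) back into (\ref{id}) to obtain an upper bound. The expansion of the ratio of partition functions used above shows that
\[
\frac{Z(\chi)}{Z(\phi_\alpha)}\ge1-F(w)-F(w'),\qquad F(w)=z\int dw''f(w,w'')\,\Gamma(w''^+-w''^-).
\]
Also $D-D_\chi=D_\chi\theta p_{1-\chi}D$, with $D_\chi\le D_\phi\le D$, and $1-\chi$ is at most $1-\phi$ plus a sum of factors $f$. Hence $I\ge D-I_1-I_2-I_3$, with all kernels taken at $(r_2,w'^-)$ and
\begin{align*}
I_1&=Cx+[F(w)+F(w')]D+D\,p_{f(w,\cdot)+f(w',\cdot)}D,\\
I_2&=\sum_{w_l\in\alpha}\big[f(w',w_l)D+D\,p_{f(w_l,\cdot)}D\big],\\
I_3&=[2-\phi(w)-\phi(w')]D+D_\phi\,\theta p_{1-\phi}D .
\end{align*}
As $I\ge0$, we may first replace the prefactor $z^2$ in (\ref{id}) by $1$. Let $U$ be a function that bounds $u_\phi$ in all environments. It will be a nonnegative combination of $1$ and $\Gamma_0(\cdot-r')$.

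The term $D$ is the Hartree-Fock potential. Since $(p_1*D)(0)\ge\zeta-C\kappa$ and $p_1\ge p_\phi$, Eq.~(\ref{contact}) shows that it contributes at most $-2g(\zeta-C\kappa)p_\phi u_\phi+|E|*U$.

In $I_2$, we cut $\alpha$ at $w_l$ using (\ref{chain}). The part before $w_l$ is bounded by $\Gamma$, the leg itself by $z$, and the part after it by $U$. Together with the errors $|E|$, the terms $I_1$ and $I_2$ then contribute at most $\Sigma*U$, for a kernel $\Sigma\ge0$ that is independent of $\phi$. The constant $Cx$ gives $O(x^2)$ in the mass $\sigma=\int\Sigma$, and so does every other term covered by the counting rule.

A single term escapes the rule. It consists of two colliding pairs, joined by two lines $\tilde D$ and one line $\Gamma_0+\eta$. Each pair has total weight $g+O(x^2)$. By H\"older's inequality or rearrangement, the integral over their relative position is largest when the three lines have a common center. It is therefore at most
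\[
\int\tilde D^2(\Gamma_0+\eta)\le4\pi\ln(1/\kappa)+C+C\eta/\kappa .
\]
Adding the direct and exchange terms, we find
\begin{equation}\label{sigma}
\sigma\le32\pi x^2L+Cx^2L^{2/3}.
\end{equation}
This is the origin of the logarithm.

The term $I_3$ is the more delicate one. It describes an attraction: the environment depletes the thermal cloud, and so lowers its repulsion. We show that a path cannot profit much from this without being absorbed by the same environment. Let $\xi_s$, $s=0,1,\dots$, be a walk made of free legs, each absorbed with probability $1-\phi(w)$. Let $\tau$ be the index of the first absorbed leg, and $\Pi(r)=\mathbb P_r(\tau\le n+1)$, with $n$ a large fixed integer. We claim that $I_3$ contributes at most $A(r)U(r)$, where
\begin{equation}\label{att}
A(r)=Cx\Big\{\Pi(r)^{1/2}+\mathbb E_r\frac{\theta^\tau}{1+|\xi_\tau-r|}\Big\}.
\end{equation}
We use throughout that $U(r_1)\le CU(r)(1+|r_1-r|)$.

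Consider first the parts of $I_3$ in which $1-\phi$ acts on $w$, on $w'$, or on a leg that ends at $w'^-$. The last case comes from the $\delta$ in the final factor $D$, and there we replace $D_\phi$ by $D$. Integrate over everything but the marked leg. If this leg is $w$, the result has $L^2$ norm $O(x)$ by (\ref{pin}). Otherwise, call the marked leg $\tilde w$. By (\ref{pin}), the result is $p_n(\tilde w^--r)$ times a function of norm $O(x)$ in $L^2\big(p_n(\tilde w^--r)\,d\tilde w\big)$. This holds for large $n$ because all the endpoints have Gaussian tails around $r$. The measure is the law of the $(n+1)$th leg of the walk, so the Cauchy-Schwarz inequality gives $Cx\,\Pi^{1/2}$.

One case needs care: $w'$ may be a closed cycle of one leg, and $d\tilde w$ is then a measure on closed legs. Here we use the product form $\phi=\phi_1\phi_2$, which gives $1-\phi\le(1-\phi_1)+(1-\phi_2)$. The law of each half of the closed leg is at most $C$ times that of the same half of the $(n+1)$th leg. For the first half this follows from $p_{1/2}\le2^{3/2}$, and for the second from $p_n(y)p_{1/2}(y')\le Cp_{n+1/2}(y+y')$. The same bound results.

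The rest of $I_3$ is
\[
\mathbb E_{r_2}\big[\theta^\tau\tilde D(\xi_\tau-w'^-)\big]\le C(1+|w'^--r|)\,\mathbb E_{r_2}\frac{\theta^\tau}{1+|\xi_\tau-r|}.
\]
By (\ref{pin}), integration over $r_1$ and $w'^-$ leaves a weight at most $Cx\,p_n(r_2-r)$. Write $p_n=p_\phi^n+(p_n-p_\phi^n)$. The first part continues the walk from $r$, at the cost of a factor $\theta^{-n}\le C$. The second has mass at most $\Pi(r)$. This proves (\ref{att}).

Set $m^2=32\pi x^2L+\frac12Kx^2L^{2/3}$. For large $K$ we have $z-2g(\zeta-C\kappa)\le1-m^2$, and $\theta\le1-m^2$. Collecting all terms and iterating, we arrive at
\begin{equation}\label{up}
u_\phi\le R_\phi\,(h+\Sigma*U+AU),\qquad R_\phi=\sum_{k\ge0}(1-m^2)^kp_\phi^k .
\end{equation}
Let $R\ge R_\phi$ be the same kernel without absorption. It obeys $R1=m^{-2}$, $R\Gamma_0\le C/m$ and $R\Gamma_0^2\le CL$. We now show that, in every environment,
\begin{equation}\label{small}
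R_\phi A\le Cx/m,\qquad R_\phi\big[A\,\Gamma_0(\cdot-r')\big]\le CxL .
\end{equation}

The walk is absorbed only once, so $R_\phi\Pi\le\sum_s\mathbb P(s<\tau\le s+n+1)\le n+1$. Thus $R_\phi(\Pi^{1/2}U)\le C(RU^2)^{1/2}$, which settles the first part of $A$. For the second, give the walk an independent lifetime $\tau_0$, with $\mathbb P(\tau_0\ge s)=(1-m^2)^s$. By the Markov property, this part is at most $Cx$ times
\[
\mathbb E\,\sup_y\sum_{s\le\tau_0}\frac{U(\xi_s)}{1+|y-\xi_s|}\le m\,RU+C\sum_{\ell\le1/m}\frac1\ell\,\mathbb E\max_\Delta H_\Delta .
\]
Here $\ell=1,2,4,\dots$, the cubes $\Delta$ form a grid of side $\ell$, and $H_\Delta=\sum_{s\le\tau_0}U(\xi_s)1_\Delta(\xi_s)$. The environment has dropped out.

Ordering the three times, as in Khas'minskii's lemma \cite{khas}, gives $\mathbb EH_\Delta^3\le6k_\Delta^2\,\mathbb EH_\Delta$, with $k_\Delta=\sup_r\mathbb E_rH_\Delta$. We use $\mathbb E\max H_\Delta\le(\sum_\Delta\mathbb EH_\Delta^3)^{1/3}$. For $U=1$, one has $k_\Delta\le C\ell^2$, so $\mathbb E\max H_\Delta\le C(\ell^4/m^2)^{1/3}$, and the sum over $\ell$ is at most $C/m$. For $U=\Gamma_0(\cdot-r')$, one has $k_\Delta\le C\ell^2/(\ell+|y-r'|)$ for any $y\in\Delta$. Then
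\[
\sum_\Delta\mathbb EH_\Delta^3\le C\ell^4\Big[\frac1{\ell^2}+\int\frac{d^3y}{y^2(\ell+|y|)^2}\Big]\le C\ell^3,
\]
and each of the $O(L)$ scales contributes $O(1)$. This proves (\ref{small}).

Having controlled every term, we can close the argument. By (\ref{sigma}) and (\ref{small}), the operator $R_\phi(\Sigma+A)$ maps the constant $1$ to a function bounded by
\[
\Theta=\sigma/m^2+Cx/m\le1-cKL^{-1/3}.
\]
Take $h=p_1(\cdot-r')$. Let $\eta'\ge0$ be the smallest number such that $u_\phi\le\Gamma_0(\cdot-r')+\eta'$ for all $\phi\le\bar\phi$ and all $r'$. It is finite by (\ref{hyp}). Since $Rp_1\le\Gamma_0$, Eq.~(\ref{up}) gives $\eta'\le C\sigma/m+CxL+\Theta\eta'$, that is, $\eta'\le C\eta/K$. Removing the last leg of a path shows that $\gamma_\phi(r,r')\le zu_\phi(r)\le\Gamma_0(r-r')+Cx+z\eta'$. For $K$ large, this is (\ref{hyp}) with $\eta/2$.

By (\ref{Q}), the bound (\ref{hyp}) holds with $\eta=0$ at $\bar\phi=1/z$. The supremum of $\gamma_\phi-\Gamma_0$ over $\phi\le\bar\phi$ and over both arguments is continuous in $\bar\phi$. Indeed, under a rescaling of $\phi$, the numerator and denominator of $\gamma_\phi$ are power series dominated by the convergent ones of the empty box, and $Z\ge1$. The supremum never lies in $(\eta/2,\eta]$, so (\ref{hyp}) holds up to $\bar\phi=1$.

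Now take $h=1$, and let $U$ be the supremum of $u_\phi$ over positions and environments. Equation (\ref{up}) gives $U\le m^{-2}+\Theta U$, so $U\le X$. The Schur test yields $\|\gamma\|\le X$.

Let $c_k$ be the total weight of $k$-leg paths from $r$. Cutting them at $i$ places and using (\ref{chain}) gives $\sum_k\binom{k+i}ic_k\le X^{i+1}$. We multiply by $(2X)^{-i}$ and sum over $i$, to find $c_k\le2Xe^{-k/2X}$. The $k$-leg contribution to $\gamma_\phi(r,r')$ is thus at most
\begin{equation}\label{tail}
\min\big\{z^kp_k(r-r'),\;CXe^{-k/2X}\big\}.
\end{equation}
Using the first bound for $k\le|r-r'|$ and the second otherwise completes the proof of (\ref{A}).

We turn to the atom number in the harmonic trap, at $\mu=\ln z$. Let the trap frequencies tend to zero while following a point where $V=\varepsilon$. Denote by $n(\varepsilon)$ the lower limit of the density there. Near this point $\phi\to e^{-\varepsilon}$. For $\varepsilon<2\mu$, Eq.~(\ref{low}) gives $n\ge\Li_{3/2}(\theta e^{-\varepsilon})-Cx\ge\zeta-C\sqrt x$.

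For $\varepsilon\ge2\mu$, put $z_\varepsilon=ze^{-\varepsilon}$ and $\Gamma_\varepsilon=\sum_{k\ge0}z_\varepsilon^kp_k$, with $p_0=\delta$. By (\ref{Q}) and the uniform tail bound (\ref{tail}), the upper limit of $G_\chi$ near our point is at most $\Gamma_\varepsilon$, uniformly in $\chi\le\phi$. We use this in (\ref{id}), keeping the factors $\phi(w)\phi(w')$, and pass to the limit. Dominated convergence applies because of (\ref{hyp}) and (\ref{contact}). Place our point at the origin, and let $G$ be a weak limit point of $G_\phi(\cdot,0)$. Both $G$ and the pointwise lower limit of $G_\phi(\cdot,0)$ are then at least
\[
\delta+\theta_\varepsilon\,p_1*G-z_\varepsilon^2\,|E|*\Gamma_\varepsilon,\qquad \theta_\varepsilon=z_\varepsilon\big[1-2g\,\Li_{3/2}(z_\varepsilon)\big].
\]
Iteration gives $n\ge\Li_{3/2}(\theta_\varepsilon)-Cx^2z_\varepsilon^2(1+\varepsilon^{-1/2})$. Next we use $(1+s)^k\ge1+ks$ with $1+s=\theta_\varepsilon e^{\varepsilon}$, and $\Li_{3/2}(z_\varepsilon)\le\Li_{3/2}(e^{-\varepsilon})+Cx\varepsilon^{-1/2}$. The result is
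\begin{equation}\label{n}
n(\varepsilon)\ge\Li_{3/2}(e^{-\varepsilon})+\big[z-1-2g\,\Li_{3/2}(e^{-\varepsilon})\big]\Li_{1/2}(e^{-\varepsilon})-Cx^2e^{-\varepsilon}(1+1/\varepsilon).
\end{equation}
For $\varepsilon<2\mu$, the same inequality holds with an additional error $C(\sqrt x+x\varepsilon^{-1/2})$.

The volume element of the trap is $(k_{\rm B}T/\hbar\bar\omega)^3\,2\sqrt{\varepsilon/\pi}\,d\varepsilon$. With this weight, all the errors integrate to $O(x^2)$. Fatou's lemma gives
\[
\liminf\Big(\frac{\hbar\bar\omega}{k_{\rm B}T}\Big)^3N\ge\zeta(3)+(z-1)\zeta(2)-2g\sum_{i,j\ge1}\frac1{i^{3/2}j^{1/2}(i+j)^{3/2}}-Cx^2 .
\]
The double sum equals $S/2$ by symmetry. Inserting (\ref{z}) proves (\ref{B}), and with it (\ref{main}).

The bound (\ref{main}) agrees with the prediction (\ref{AT}) up to the remainder, and (\ref{z}) agrees in the same way with the critical chemical potential of \cite{at}. The derivation also explains why Gerbier {\it et al.} \cite{gerbier} saw only the mean-field shift. The central region, where the density is least well controlled, affects the atom number by at most $O(x^2)$. At logarithmic order, critical fluctuations enter only through the threshold $z$. In a uniform gas the central density is what matters. There, (\ref{low}) limits the relative increase of $T_{\rm c}$ to $CxL^{2/3}$, compared with order $\sqrt x$ in \cite{su,nnss}.

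In summary, we have shown from the many-body Hamiltonian that weak repulsion lowers the critical temperature of a trapped Bose gas. Critical fluctuations can offset the mean-field shift by at most $[a_2+o(1)]\,x_0^2\ln(1/x_0)$. The result is one-sided and asymptotic. We have not evaluated the constants $C$ and $x_*$, so it gives no numerical error bar at the parameters of \cite{gerbier,smith}, and it does not reach the nonperturbative $x_0^2$ term. The opposite inequality would require a proof of condensation close to the transition, well beyond the recent proof at low temperature \cite{openai}.

\end{document}
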